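\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Oh}{O^*}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\one}{\mathbf 1}

\title{Computing the Chromatic Number is\\ Superpolynomially Faster than $2^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the chromatic number of an $n$-vertex graph deterministically in time $2^{n-\Omega(n^{1/3}/\log^{4/3}n)}$. To our knowledge, this is the first superpolynomial improvement for all graphs over the $\Oh(2^n)$ algorithm of [Bj\"orklund, Husfeldt, Koivisto, SICOMP 2009]. We also solve $k$-coloring in time $\Oh((2-\varepsilon_k)^n)$ with $\varepsilon_k=\Omega(1/(k^2\log^4k))$, uniformly in $k$, and obtain the same base for $k$-list-coloring over arbitrary palettes. In [Zamir, 2026] the saving was the reciprocal of a tower of height $\Theta(k)$.

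The recently announced refutations of the Exponential Time Hypothesis give stronger bounds for constant $k$, but not for polynomially large $k$. We do not use them. Our main tool is a monotone statistic of vertex sets that is unusually small on both sides of a suitable split of the color classes.
\end{abstract}

\tableofcontents

\section{Introduction}

Deciding whether a graph is $k$-colorable, and finding the least such $k$, are central problems in the study of exact exponential algorithms. Bj\"orklund, Husfeldt and Koivisto~\cite{BHK09} solved both in $\Oh(2^n)$ time. Until this year, a smaller base was known only for $k\le6$~\cite{BE05,Zam21}.

Two developments then changed the picture for constant $k$. First, Zamir~\cite{Zam26} and Pratt~\cite{Pra26} independently gave randomized $(2-\varepsilon_k)^n$ time algorithms for every fixed $k$. Zamir's algorithm also solves $k$-list-coloring over an arbitrary palette, and its $1/\varepsilon_k$ is a tower of height $\Theta(k)$. Pratt's saving is larger, but the proved bound is still at most exponentially small in $k$. Second, OpenAI~\cite{Ope26} and Anthropic~\cite{Ant26} announced subexponential algorithms for $3$-SAT, refuting the Exponential Time Hypothesis (ETH). By the reductions of~\cite{IPZ01}, these give $2^{o(n)}$ time for $k$-coloring and $k$-list-coloring for each fixed $k$.

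Neither development reaches the chromatic number. The new SAT algorithms divide the exponent by roughly $\sqrt{\log n}$. Writing down a coloring takes $n\log k$ bits, so encoding it directly gains nothing once $\log k\ge\sqrt{\log n}$. Subsequent algorithms for Set Cover~\cite{KKN26,CMZ26} apply to sets of size at most a small multiple of $\log n$, and hence to graphs whose independent sets are that small. For $k=n^{1/4}$, say, we know of no earlier bound better than $\Oh(2^n)$. We improve that bound for every number of colors.

\begin{theorem*}
The chromatic number of an $n$-vertex graph can be computed deterministically in time $2^{\,n-\Omega(n^{1/3}/\log^{4/3}n)}$.
\end{theorem*}

Behind this is a version of the main theorem of~\cite{Zam26} that is deterministic, has an inverse polynomial saving, and allows $k$ to grow with $n$. Recall that in $k$-list-coloring each vertex must take a color from its own list of at most $k$ colors.

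\begin{theorem*}
There is an absolute constant $c>0$ such that, for all $k\ge2$ and $\varepsilon_k=c/(k^2\log^4k)$, $k$-coloring can be solved deterministically in time $\Oh((2-\varepsilon_k)^n)$. The same holds for $k$-list-coloring over an arbitrary palette, with an additional factor $2^{O(k)}$. The hidden polynomial does not depend on $k$.
\end{theorem*}

For constant $k$ this running time is superseded by~\cite{Ope26,Ant26}. The advance over those works is for growing $k$. We do not obtain a $(2-\varepsilon)^n$ algorithm for the chromatic number, and that question remains open.

\paragraph{Other related works.}
Speedups for sparse graphs were given in~\cite{BHKK10,CP15,GKM16,Zam21}, and for almost-regular graphs in~\cite{Zam23}. Nederlof's Set Cover algorithm~\cite{Ned16} gives a saving of $\Omega(\sigma^4n)$ in the exponent when the number of colors is $\sigma n$. A $1.99982^n$ algorithm for the chromatic number was derived in~\cite{BCHKP25} from the asymptotic rank conjecture; see~\cite{CMZ26} for an account of recent counterexamples to such rank predictions.

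\section{Overview}

Split the palette into two parts. A coloring then splits the vertices into a set $X$ and its complement, which can be colored independently. Trimmed M\"obius inversion~\cite{BHKK10} decides colorability for all members of a down-closed family of vertex sets, in time proportional to the size of the family. It therefore suffices to find small down-closed families that contain both sides of some split. The algorithms of~\cite{Zam23,Zam26,Pra26} can be viewed in this way. There the gain comes from known blocks of vertices that one side must avoid, and such blocks are expensive to find.

Our main family is defined by a statistical test and requires no guessing. No edge lies inside a color class, so an even split of $k$ equal classes cuts about a $\frac12+\frac1{2k}$ fraction of the edges. This is the phenomenon behind Hoffman's eigenvalue bound~\cite{Hof70}. A random vertex set is exponentially unlikely to cut so many edges.

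The difficulty is that the family must be down-closed. The number of edges inside $X$ is monotone in $X$, but an even split need not exist, and one extra color class is enough to cancel the deficit of edges. We subtract a term that compensates for the size of $X$, and add a correction that restores monotonicity. The correction is negligible in a subgraph whose degrees are at least logarithmic in $k$. A rounding argument then supplies a good split for arbitrary class sizes.

The resulting saving is about $q^2n$, where $q$ is the probability that two vertices, sampled by degree, have the same color. For $k$-coloring we always have $q\ge1/k$. When $q$ is small, the classes are numerous and we can afford to arrange them around a small sample of vertices. This saves about $1/q$, and the two bounds meet at $n^{1/3}$. Finally, if there is no suitable subgraph, then coloring a few vertices by brute force leaves a sparse graph. Its lists can be cut to logarithmic length, and we apply the same method again.

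\subsection{Organization and reading guide}
Section~\ref{sec:background} states the standard tools. Section~\ref{sec:warmup} treats a special case that shows where the saving comes from. Section~\ref{sec:general} contains the full proof and does not depend on Section~\ref{sec:warmup}. Section~\ref{sec:discussion} lists what remains open.

\section{Background}\label{sec:background}

Throughout, $G=(V,E)$ has $n$ vertices and $N[v]$ is the closed neighborhood of $v$. Logarithms are base two, and $a_+=\max\{a,0\}$. A list-coloring instance has lists $L(v)$ and palette $P=\bigcup_vL(v)$. Ordinary $k$-coloring is the case $L(v)=[k]$. As in~\cite{Zam21}, an instance is \emph{$(\alpha,\Delta)$-bounded} if at least $\alpha n$ vertices have degree at most $\Delta$. All constants hidden in $O(\cdot)$ and $\Omega(\cdot)$ are absolute, as is the degree of the polynomial hidden in $\Oh(\cdot)$.

\subsection{Trimming lists and fixing colors}

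We use two operations, neither of which changes the vertex set.

To \emph{trim} an instance, cut every list with more than $\deg(v)+1$ colors down to $\deg(v)+1$ colors. This preserves colorability, since the affected vertices can be colored last, greedily.

To \emph{fix} a set $B\subseteq V$, branch over the list colorings of $G[B]$. In each branch, replace the lists on $B$ by the chosen singletons, remove each chosen color from the lists of the neighbors outside $B$, and delete all edges meeting $B$. Discard branches with an empty list. The instance is colorable if and only if some branch is. If all lists have size at most $k$, there are at most $k^{|B|}$ branches.

\subsection{Coloring with two small tables}

Call a family $\D\subseteq2^V$ \emph{admissible} if it is closed under taking subsets and has a polynomial-time membership test. The next lemma is an instance of trimmed M\"obius inversion~\cite{BHKK10}.

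\begin{lemma}[Two tables]\label{lem:tables}
Given $S\subseteq P$ and admissible families $\D_1,\D_2$, we can decide in time $\Oh(|\D_1|+|\D_2|)$ whether there is a list coloring $\varphi$ with $\varphi^{-1}(S)\in\D_1$ and $V\setminus\varphi^{-1}(S)\in\D_2$.
\end{lemma}

\begin{proof}
List $\D_1$ by depth-first search, adding vertices in increasing order. For $c\in S$, let $i_c(Z)$ count the independent subsets of $Z$ all of whose vertices have $c$ in their list. These numbers are computed on $\D_1$ from $i_c(\varnothing)=1$ and
\[
 i_c(Z)=i_c(Z\setminus\{v\})+[c\in L(v)]\cdot i_c(Z\setminus N[v])\qquad(v\in Z).
\]
By inclusion--exclusion, $G[Z]$ is list colorable from $S$ exactly when
\[
 \sum_{Y\subseteq Z}(-1)^{|Z\setminus Y|}\prod_{c\in S}i_c(Y)>0 .
\]
All these sums are obtained in $n$ passes over $\D_1$: the pass for $v$ subtracts the entry of $Z\setminus\{v\}$ from the entry of each $Z\ni v$. All integers have polynomial length. Do the same for $\D_2$ and $P\setminus S$, and look for two colorable sets that are complementary.
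\end{proof}

With $\D_1=\D_2=2^V$ this is the $\Oh(2^n)$ algorithm. A positive answer always certifies that the instance is colorable. For our algorithms we therefore only need to check that, on a colorable instance, some call to Lemma~\ref{lem:tables} succeeds.

\subsection{Concentration and hashing}

\begin{lemma}[Bounded differences~\cite{McD89}]\label{lem:mcd}
Suppose that adding a vertex $v$ to a set changes $f:2^V\to\mathbb R$ by at most $c_v$ in absolute value. Let $\E f$ be the mean of $f$ over $2^V$. For $t\ge0$, at most $2^n\exp(-2t^2/\sum_vc_v^2)$ sets $Z$ satisfy $f(Z)\le\E f-t$.
\end{lemma}

We also use universal hashing~\cite{CW79}: for every $K$ there is an explicit family of $O((|P|+K)^2)$ maps $h:P\to[K]$ in which any two distinct colors collide under at most a $1/K$ fraction of the maps.

\section{Warm-up: An even number of equal classes}\label{sec:warmup}

Suppose that $k$ is even, that $G$ has a perfect matching $M$, and that we seek a $k$-coloring whose classes all have size $n/k$. Let $X$ be the union of $k/2$ random classes. The ends of an edge lie in different classes, so the edge is inside $X$ with probability
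\[
 \frac{(k/2)(k/2-1)}{k(k-1)}=\frac14-\frac1{4(k-1)} .
\]
As $|X|=n/2$, the sets $X$ and $V\setminus X$ contain equally many edges of $M$. Hence for some choice of classes both belong to
\[
 \D=\Bigl\{Z:\ Z\text{ contains at most }\Bigl(\frac14-\frac1{4k}\Bigr)|M|\text{ edges of }M\Bigr\}.
\]
This family is admissible. By Hoeffding's inequality it has at most $2^ne^{-n/(16k^2)}$ members, so Lemma~\ref{lem:tables} already saves $\Omega(n/k^2)$ in the exponent.

The argument is fragile. For odd $k$, the union of $(k+1)/2$ random classes contains an edge with probability $\frac14+\frac1{4k}$, which is on the wrong side of $\frac14$. The general algorithm needs a test that tolerates such an imbalance.

\section{The general algorithm}\label{sec:general}

Fix the constant $\theta=1/24000$. A \emph{$(d,D)$-subgraph} of $G$ is a subgraph $H$ on the vertex set $V$, with $m\ge1$ edges, in which every degree $d_v$ is either $0$ or in $[d,D]$. Note that $\sum_vd_v^2\le2mD$. For $Z\subseteq V$, let $e(Z)$ be the number of edges of $H$ inside $Z$, let $d_Z(v)$ be the number of $H$-neighbors of $v$ in $Z$, and let $\vol(Z)=\sum_{v\in Z}d_v$.

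Given a partition of $V$ into groups $V_1,\dots,V_K$, let $2mA_{ij}$ be the number of ordered pairs $(u,v)\in V_i\times V_j$ that are adjacent in $H$. The matrix $A$ is symmetric and nonnegative, and its entries sum to one. Put
\begin{equation}\label{eq:params}
 \nu=A\one,\qquad q=\|\nu\|_2^2,\qquad \tau=\operatorname{tr}A .
\end{equation}
Thus $\nu_i=\vol(V_i)/2m$, and $\tau$ is the fraction of the edges of $H$ that lie inside groups. If $x\in\{\pm1\}^K$ and $X$ is the union of the groups with $x_i=1$, then
\begin{equation}\label{eq:XA}
 \vol(X)=m\bigl(1+\langle\nu,x\rangle\bigr),\qquad
 e(X)=\frac m4\bigl(1+2\langle\nu,x\rangle+x^{\mathsf T}Ax\bigr).
\end{equation}

\subsection{Splitting the colors}

We first find a split that cuts many edges and is nearly balanced. The last step of the proof is pipage rounding~\cite{AS04}.

\begin{lemma}[Splitting]\label{lem:split}
Let $A$ be a symmetric nonnegative matrix whose entries sum to one, and define $\nu,q,\tau$ by~\eqref{eq:params}. There is a sign vector $x$ with
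\[
 x^{\mathsf T}Ax+4\theta\,|\langle\nu,x\rangle|\le-\frac q{30}+2\tau .
\]
\end{lemma}

\begin{proof}
Assume first that $\tau=0$. Discard the indices with $\nu_i=0$, and write $Q(y)=y^{\mathsf T}Ay$. Call $i$ \emph{heavy} if $\nu_i>100q$, and \emph{light} otherwise. The total $\nu$-mass $\mu$ of the heavy indices satisfies $100q\mu\le q$, so $\mu\le0.01$. If a heavy index $i$ exists, then $100q<\nu_i\le\sqrt q$, so $\sqrt q<0.01$. Define the penalty
\[
 \Gamma(y)=2\sum_{i\text{ heavy}}\nu_i^2(1-y_i^2).
\]

\emph{Step 1: a balanced fractional point.} Choose $s_i$ independently and uniformly from $\{\pm1\}$ for heavy $i$ and from $\{\pm\frac12\}$ for light $i$. Put
\[
 b=\langle\nu,s\rangle,\qquad y=\frac{s-b\one}{1+|b|}.
\]
Then $\langle\nu,y\rangle=0$ and $|b|\le0.505$. Light coordinates satisfy $|y_i|\le0.7$. Heavy coordinates satisfy $0\le1-y_i^2\le4|b|/(1+|b|)^2$. Since $A\one=\nu$, we have $(1+|b|)^2Q(y)=Q(s)-b^2$. The diagonal of $A$ is zero, so $\E\,Q(s)=0$. Also $q/4\le\E\,b^2\le q$.

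If there is no heavy index then $\Gamma=0$. Otherwise $\E[(1+|b|)^2\Gamma(y)]\le8q\sqrt q\le0.08q$. In both cases
\[
 \E\bigl[(1+|b|)^2\bigl(Q(y)+\Gamma(y)\bigr)\bigr]\le-0.17q .
\]
As $(1+|b|)^2\le2.27$, some outcome has $Q(y)+\Gamma(y)\le-q/15$. Fix it.

\emph{Step 2: rounding the heavy coordinates.} For a heavy index $i$, consider the direction
\[
 u=e_i-\frac{\nu_i}{1-\mu}\one_{\rm light}.
\]
It is orthogonal to $\nu$. Since $A$ is nonnegative and $A_{ii}=0$, we have $Q(u)\le\nu_i^2/(1-\mu)^2\le2\nu_i^2$. Hence $Q+\Gamma$ is concave along $u$, and we can move along $u$ until $y_i\in\{\pm1\}$ without increasing it. Do this once for each heavy index. Each light coordinate moves by at most $2\mu/(1-\mu)<0.03$ in total, so it stays in $[-1,1]$. Now $\Gamma(y)=0$ and $Q(y)\le-q/15$.

\emph{Step 3: rounding the light coordinates.} While two coordinates $y_i,y_j$ lie in $(-1,1)$, move along $e_i/\nu_i-e_j/\nu_j$. This direction is orthogonal to $\nu$, and $Q$ is concave along it because $A_{ij}\ge0=A_{ii}=A_{jj}$. So we can reach the boundary of the cube in one of these two coordinates without increasing $Q$. In the end at most one coordinate is fractional, and it is light. As $Q$ is affine in that coordinate, we can round it without increasing $Q$.

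The resulting sign vector has $Q(x)\le-q/15$ and $|\langle\nu,x\rangle|\le200q$. Since $4\theta\cdot200=1/30$, this proves the case $\tau=0$.

The case $\tau=1$ is trivial. For $0<\tau<1$, write $A$ as $(1-\tau)A'$ plus its diagonal part, and let $\nu',q'$ be the parameters of $A'$. From $\|\nu\|_2\le(1-\tau)\|\nu'\|_2+\tau$ we get $q\le(1-\tau)q'+2\tau$. The vector $x$ found for $A'$ then satisfies
\[
 x^{\mathsf T}Ax+4\theta|\langle\nu,x\rangle|\le-\frac{(1-\tau)q'}{30}+(1+4\theta)\tau\le-\frac q{30}+2\tau.\qedhere
\]
\end{proof}

\subsection{The edge test}

Put $\lambda=\frac12-\theta$. For a $(d,D)$-subgraph $H$, define
\[
 \Psi(Z)=e(Z)-\lambda\vol(Z)-\sum_{v\notin Z}\bigl(\lambda d_v-d_Z(v)\bigr)_+ .
\]
The second term removes almost all dependence on the size of $Z$. The third term makes $\Psi$ monotone.

\begin{lemma}[Edge test]\label{lem:edge}
Let $R\ge1$ be an integer, and let $H$ be a $(d,D)$-subgraph with $m$ edges, where $d\ge3\theta^{-2}\log(2R)$. The family
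\[
 \mathcal E=\Bigl\{Z\subseteq V:\ \Psi(Z)\le\Bigl(\frac14-\lambda\Bigr)m-\frac m{240R}\Bigr\}
\]
is admissible and has at most $2^{\,n-\Omega(m/(R^2D))}$ members. For every partition of $V$ with $q\ge1/R$ and $\tau\le1/(120R)$, some union $X$ of groups satisfies both $X\in\mathcal E$ and $V\setminus X\in\mathcal E$.
\end{lemma}

\begin{proof}
Add a vertex $w\notin Z$ to $Z$. The first two terms of $\Psi$, together with the disappearing summand of $w$, change by
\[
 d_Z(w)-\lambda d_w+\bigl(\lambda d_w-d_Z(w)\bigr)_+=\bigl(d_Z(w)-\lambda d_w\bigr)_+\in[0,d_Z(w)] .
\]
The summand of each of the $d_w-d_Z(w)$ neighbors of $w$ outside $Z$ decreases by an amount in $[0,1]$. The other summands do not change. Therefore
\begin{equation}\label{eq:mono}
 0\le\Psi(Z\cup\{w\})-\Psi(Z)\le d_w ,
\end{equation}
and $\mathcal E$ is admissible.

For uniformly random $Z$ we have $\E\,e(Z)=m/4$ and $\E\vol(Z)=m$. Let $v$ have $d_v>0$. Its summand is at most $d_v/2$, and it appears with a nonzero value only if $v\notin Z$ and $d_Z(v)<\lambda d_v$. By Hoeffding's inequality this has probability at most $\frac12e^{-2\theta^2d}\le1/(480R)$. Summing over $v$ gives
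\[
 \E\Psi\ge\Bigl(\frac14-\lambda\Bigr)m-\frac m{480R}.
\]
By~\eqref{eq:mono} and Lemma~\ref{lem:mcd}, $|\mathcal E|\le2^n\exp\bigl(-m/(480^2R^2D)\bigr)$.

Finally, take $x$ from Lemma~\ref{lem:split}, and let $X$ be the corresponding union of groups. By~\eqref{eq:XA},
\[
 \Psi(X)\le e(X)-\lambda\vol(X)=\Bigl(\frac14-\lambda\Bigr)m+\frac m4\bigl(x^{\mathsf T}Ax+4\theta\langle\nu,x\rangle\bigr).
\]
The last bracket is at most $-q/30+2\tau\le-1/(60R)$, so $X\in\mathcal E$. The same computation for $-x$ gives $V\setminus X\in\mathcal E$.
\end{proof}

\subsection{Colorings with many small classes}

It remains to handle small $q$. For ordinary coloring we use the freedom to reorder the classes, an idea that also underlies~\cite{Koi09,Ned16}.

\begin{proposition}\label{prop:coloring}
Let $H$ and $R$ be as in Lemma~\ref{lem:edge}. For every $k\le n$, $k$-coloring can be solved in time
\[
 \Oh\bigl(2^{\,n-\Omega(m/(R^2D))}+2^{\,n-\Omega(R)}\bigr).
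\]
If $k\le R$, the second term can be omitted.
\end{proposition}

\begin{proof}
Fix a $k$-coloring and partition $V$ into its classes, so that $\tau=0$. After renaming colors, any union of classes uses the colors $S=\{1,\dots,j\}$ for some $0\le j\le k$. We try all these $S$ in every call to Lemma~\ref{lem:tables}.

First call the lemma with $\D_1=\D_2=\mathcal E$. This succeeds if $q\ge1/R$, which always holds when $k\le R$ because $q\ge1/k$.

Suppose now that $q<1/R$. Since $\nu$ has at most $2m$ nonzero entries, $R<2m$. Put $r=\lfloor R/32\rfloor$. We may assume $r\ge1$, as otherwise the $\Oh(2^n)$ algorithm meets the bound. Form a sequence of length $2m$ in which each $v$ occurs $d_v$ times. Take a prime $p\in[2m,4m]$, and for $0\le z<p$ let $\pi(z)$ be the entry in position $z\bmod2m$. For $(a,b)\in\mathbb Z_p^2$ define
\[
 u_i=\pi\bigl((a+bi)\bmod p\bigr)\quad(1\le i\le2r),\qquad
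 U_1=\{u_1,\dots,u_r\},\quad U_2=\{u_{r+1},\dots,u_{2r}\}.
\]
For every $(a,b)$ with $|U_1|,|U_2|\ge3r/4$, call Lemma~\ref{lem:tables} with
\[
 \D_1=\{Z:|Z\cap U_2|\le|U_2|/3\},\qquad \D_2=\{Z:|Z\cap U_1|\le|U_1|/3\}.
\]
By Lemma~\ref{lem:mcd}, each of these families has at most $2^ne^{-r/24}$ members.

For random $(a,b)$ the $u_i$ are pairwise independent, and each lies in class $t$ with probability at most $2\nu_t$. The expected number of pairs $i<j$ for which $u_i,u_j$ have the same color is thus at most $2r^2\cdot4q\le r/4$. Fix $(a,b)$ with at most $r/4$ such pairs. Then $|U_1|,|U_2|\ge3r/4$. Let $X$ be the union of the classes meeting $U_1$. We have $|X\cap U_2|\le r/4\le|U_2|/3$, and $V\setminus X$ misses $U_1$. So the corresponding call succeeds.
\end{proof}

With lists, colors cannot be renamed. Instead, a short list reveals a little about the side on which its vertex falls. For $\ell\ge1$ put
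\[
 d(\ell)=\bigl\lceil3\theta^{-2}\log(96\ell)\bigr\rceil .
\]

\begin{proposition}\label{prop:list}
Suppose we are given a $(d,D)$-subgraph with $m$ edges and $d\ge d(\ell)$, in which every edge has an endpoint whose list has size at most $\ell$. Then list coloring can be solved in time $2^{O(\ell)}\cdot\Oh\bigl(2^{\,n-\Omega(m/(\ell^2D))}\bigr)$.
\end{proposition}

\begin{proof}
Put $R=48\ell$ and $K=120R$. Go over all maps $h:P\to[K]$ in a universal family and all $x\in\{\pm1\}^K$, and let $S=\{c:x_{h(c)}=1\}$. Define
\[
 b_v=\operatorname{sign}\Bigl(\sum_{g\in h(L(v))}x_g\Bigr)\in\{-1,0,1\}
\]
if $|L(v)|\le\ell$, and $b_v=0$ otherwise. With the nonnegative weights $w^\pm(v)=d_v(1\pm b_v)$, let
\[
 \D^\pm=\bigl\{Z:\ w^\pm(Z)\le w^\pm(V)/2-m/\sqrt R\bigr\}.
\]
These families are admissible. Since $\sum_vw^\pm(v)^2\le8mD$, each has at most $2^ne^{-m/(4RD)}$ members. Call Lemma~\ref{lem:tables} with $(\mathcal E,\mathcal E)$ and with $(\D^-,\D^+)$. The total time is as claimed.

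Fix a list coloring $\varphi$, and partition $V$ by the value of $h(\varphi(v))$. The ends of each edge have distinct colors, so some $h$ gives $\tau\le1/K$. Fix this $h$. If $q\ge1/R$, then Lemma~\ref{lem:edge} shows that a call with $(\mathcal E,\mathcal E)$ succeeds.

Otherwise choose $x$ uniformly at random. Write $z_v=x_{h(\varphi(v))}$ and
\[
 \delta=\frac1{2m}\sum_vd_vz_v=\langle\nu,x\rangle,\qquad
 \beta=\frac1{2m}\sum_vd_vb_vz_v .
\]
Then $\E|\delta|\le\sqrt q<1/\sqrt R$. A sum $a$ of $j$ independent signs has $\E a^2=j$ and $\E a^4\le3j^2$, so $\E|a|\ge\sqrt{j/3}$ by H\"older's inequality. If $|L(v)|\le\ell$, then $z_v$ is one of the $j\le\ell$ signs whose sum $a$ defines $b_v$. By symmetry, $\E[b_vz_v]=\E|a|/j\ge1/\sqrt{3\ell}$. Such vertices carry at least half of the total degree, so $\E\beta\ge1/\sqrt{12\ell}=2/\sqrt R$.

Hence some $x$ has $\beta-|\delta|\ge1/\sqrt R$. For this $x$ and $X=\varphi^{-1}(S)$,
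\[
 w^-(X)-\tfrac12w^-(V)=m(\delta-\beta),\qquad
 w^+(V\setminus X)-\tfrac12w^+(V)=-m(\delta+\beta).
\]
Both quantities are at most $-m/\sqrt R$, so the call with $(\D^-,\D^+)$ succeeds.
\end{proof}

\subsection{Sparse graphs}

A graph without a useful subgraph is close to being sparse.

\begin{lemma}[Dichotomy]\label{lem:dichotomy}
Given an $n$-vertex graph $F$ and integers $1\le d\le D$, we can find in polynomial time either
\begin{enumerate}
\item[(a)] a $(d,D)$-subgraph of $F$ with at least $dn$ edges, or
\item[(b)] a set $B$ of at most $4dn/D$ vertices such that $F-B$ has at most $2dn$ edges and maximum degree at most $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Greedily build an edge-maximal subgraph $H_0$ of maximum degree at most $D$. If it has at least $2dn$ edges, repeatedly delete all edges at a vertex whose degree is positive and less than $d$. Fewer than $dn$ edges are deleted, which gives (a). Otherwise let $B$ be the set of vertices of degree $D$ in $H_0$. Then $|B|\le4dn/D$, and by maximality every edge of $F-B$ belongs to $H_0$.
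\end{proof}

For very small degrees we use a local argument. The next lemma is a quantitative form of the low-degree theorem of~\cite{Zam21}. Its proof combines closed neighborhoods, as in~\cite{BHKK10}, with a degree-gap argument of the kind used in~\cite{CP15,GKM16,Zam21}.

\begin{lemma}[Very small degrees]\label{lem:base}
Let $k\ge2$ and $\Delta\ge1$ be integers, and let $T=\lceil2^{\Delta+6}(\Delta+1)^2\log k\rceil$. Then $(\alpha,\Delta)$-bounded instances of $k$-list-coloring can be solved in time $\Oh(2^{(1-s)n})$, where $s=\alpha T^{-2\Delta-2}$.
\end{lemma}

\begin{proof}
Let $U$ be the set of vertices of degree at most $\Delta$. The \emph{load} of a vertex $v$ is the number of $u\in U$ with $v\in N[u]$. The loads sum to at most $(\Delta+1)|U|$. So for some $0\le i\le2\Delta+1$, the loads that lie in $(T^i,T^{i+1}]$ sum to at most $|U|/2$. Let $B$ be the set of vertices of load greater than $T^{i+1}$. It is disjoint from $U$, where loads are at most $\Delta+1$.

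For at least half of the vertices $u\in U$, all members of $N[u]\setminus B$ have load at most $T^i$. Among these vertices, greedily choose a set $W$ for which the sets $N[u]\setminus B$ are pairwise disjoint. Then
\[
 r:=|W|\ge\rho:=\frac{|U|}{2(\Delta+1)T^i},\qquad
 |B|\log k\le\frac{(\Delta+1)|U|\log k}{T^{i+1}}\le2^{-\Delta-5}\rho .
\]
Fix $B$ and consider one branch. In it, the closed neighborhoods of the vertices of $W$ are disjoint.

If at least $r/2$ vertices of $W$ have singleton lists, fix them and delete them. The branch is then solved in time $\Oh(2^{n-r/2})$.

Otherwise choose two colors from each of at least $r/2$ lists on $W$. The greedy algorithm for maximum cut finds $S\subseteq P$ separating at least half of these pairs. Take disjoint sets $W_1,W_2\subseteq W$, each of size $\lfloor r/8\rfloor$, of vertices whose pairs are separated. Let
\[
 \D_j=\{Z:\ N[u]\not\subseteq Z\text{ for all }u\in W_j\}\qquad(j=1,2).
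\]
These families are admissible, and each has at most $2^n(1-2^{-\Delta-1})^{\lfloor r/8\rfloor}=O(2^{\,n-2^{-\Delta-4}r})$ members.

Take any coloring of the branch. If $u\in W_1$ and all of $N[u]$ is colored from $S$, recolor $u$ with a color of its list outside $S$. This keeps the coloring proper. Treat $W_2$ in the same way, with $S$ and $P\setminus S$ exchanged. The neighborhoods are disjoint, so these changes do not interfere. Thus Lemma~\ref{lem:tables}, applied to $S,\D_1,\D_2$, decides the branch.

Every branch costs $\Oh(2^{\,n-2^{-\Delta-4}\rho})$. The total cost is therefore $\Oh(2^{\,n-2^{-\Delta-5}\rho})$, and $2^{-\Delta-5}\rho\ge|U|/T^{i+1}\ge sn$.
\end{proof}

The dependence on $\Delta$ in Lemma~\ref{lem:base} is poor. Proposition~\ref{prop:list} lets us replace $\Delta$ by its logarithm at a polynomial cost.

\begin{lemma}[Degree reduction]\label{lem:step}
Let $k\ge2$ and $\Delta\ge1$ be integers, let $0<\alpha,s\le1$, and put $\Delta'=\lfloor8d(\Delta+1)/\alpha\rfloor$. Suppose that $(\alpha/2,\Delta')$-bounded $k$-list-coloring can be solved in time $f\cdot\Oh(2^{(1-s)n})$. Then $(\alpha,\Delta)$-bounded $k$-list-coloring can be solved in time
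\[
 \bigl(f+2^{O(\Delta)}\bigr)\cdot\Oh\bigl(2^{(1-s')n}\bigr),\qquad s'=\Omega\Bigl(\frac s{\Delta^2\log k}\Bigr).
\]
\end{lemma}

\begin{proof}
Trim the instance. The set $U$ of vertices of degree at most $\Delta$ then has lists of size at most $\ell=\Delta+1$. Apply Lemma~\ref{lem:dichotomy} to the graph $F$ formed by the edges meeting $U$, with $d=d(\ell)$ and $D=\lceil8d\log k/s\rceil$.

In case (a) we have $m/D=\Omega(sn/\log k)$, and Proposition~\ref{prop:list} gives the bound.

In case (b), fix $B$. There are at most $k^{4dn/D}\le2^{sn/2}$ branches. In each of them the degrees on $U$ sum to at most $4dn$, so at most $\alpha n/2$ vertices of $U$ have degree greater than $8d/\alpha$. Each branch is therefore $(\alpha/2,\Delta')$-bounded, and the total time is $f\cdot\Oh(2^{(1-s/2)n})$.
\end{proof}

\begin{proposition}\label{prop:sparse}
There is an absolute constant $\kappa_0$ such that the following holds for every integer $\kappa\ge\kappa_0$. Put $\Lambda=\log\kappa$, $d=d(\kappa)$ and $D=\lceil d\Lambda^4\rceil$. Given an instance of $\kappa$-list-coloring, we can either find in polynomial time a $(d,D)$-subgraph with $m/D\ge n/(2\Lambda^4)$, or solve the instance in time $\kappa^{O(1)}\cdot\Oh(2^{\,n-4n/\Lambda^3})$.
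\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:dichotomy} to $G$. Case (a) gives the subgraph. In case (b), fix $B$ and trim each of the at most $\kappa^{4dn/D}\le2^{4n/\Lambda^3}$ branches. A branch has maximum degree at most $D$, so its lists have size at most $k'=D+1$, where $\log k'=O(\log\Lambda)$. It has at most $2dn$ edges, so it is $(\frac12,\Delta_1)$-bounded with $\Delta_1=8d=O(\Lambda)$.

Apply Lemma~\ref{lem:step} twice, with list size $k'$. The first application reduces to $(\frac14,\Delta_2)$-bounded instances with $\Delta_2=O(\log\Lambda)$. The second reduces to $(\frac18,\Delta_3)$-bounded instances with $\Delta_3=O(\log\log\Lambda)$. For the latter, Lemma~\ref{lem:base} has $T=(\log\Lambda)^{O(1)}$ and gives the saving
\[
 s_3\ge(\log\Lambda)^{-O(\log\log\Lambda)}=\Lambda^{-o(1)}\qquad(\kappa\to\infty).
\]
Going back through the two applications gives
\[
 s_2=\Omega\Bigl(\frac{s_3}{\Delta_2^2\log k'}\Bigr)\ge\Lambda^{-o(1)},\qquad
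 s_1=\Omega\Bigl(\frac{s_2}{\Delta_1^2\log k'}\Bigr)\ge\Lambda^{-2-o(1)},
\]
with an additional factor $2^{O(\Delta_1)}=\kappa^{O(1)}$. For $\kappa_0$ large enough we have $s_1\ge8/\Lambda^3$. Multiplying by the number of branches proves the claim.
\end{proof}

\subsection{Putting the pieces together}

\begin{theorem}[$k$-Coloring and List Coloring]\label{thm:k}
There is an absolute constant $c>0$ such that, for all $k\ge2$ and $\varepsilon_k=c/(k^2\log^4k)$, there are deterministic algorithms for $k$-coloring in time $\Oh((2-\varepsilon_k)^n)$ and for $k$-list-coloring in time $2^{O(k)}\cdot\Oh((2-\varepsilon_k)^n)$.
\end{theorem}

\begin{proof}
For $k<\kappa_0$ both problems are special cases of $\kappa_0$-list-coloring. After adjusting $c$, we may thus assume $k\ge\kappa_0$. For $k$-coloring we may also assume $k\le n$, so factors $k^{O(1)}$ are polynomial.

Apply Proposition~\ref{prop:sparse} with $\kappa=k$. If it solves the instance, we are done. Otherwise we have a $(d(k),D)$-subgraph with $m/D\ge n/(2\log^4k)$. For $k$-coloring use Proposition~\ref{prop:coloring} with $R=k$, and for $k$-list-coloring use Proposition~\ref{prop:list} with $\ell=k$. Both save $\Omega(n/(k^2\log^4k))$ in the exponent. Finally, $2^{1-\varepsilon}\le2-\varepsilon$ for $0\le\varepsilon\le1$.
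\end{proof}

\begin{theorem}[Chromatic number]\label{thm:chi}
The chromatic number can be computed deterministically in time $2^{\,n-\Omega(n^{1/3}/\log^{4/3}n)}$.
\end{theorem}

\begin{proof}
Assume that $n$ is large, and put $R=\lfloor(n/\log^4n)^{1/3}\rfloor$. For each $k\le n$, decide $k$-colorability as follows. Apply Proposition~\ref{prop:sparse} with $\kappa=n$. If it solves the instance, it saves $4n/\log^3n\ge R$ in the exponent. Otherwise it returns a $(d(n),D)$-subgraph with
\[
 \frac m{R^2D}\ge\frac n{2R^2\log^4n}\ge\frac R2 .
\]
Since $d(n)\ge3\theta^{-2}\log(2R)$, Proposition~\ref{prop:coloring} applies and takes $\Oh(2^{\,n-\Omega(R)})$ time. The polynomial factors are absorbed in $2^{-\Omega(R)}$.
\end{proof}

\section{Discussion and open problems}\label{sec:discussion}

The main question is still whether the chromatic number can be computed in time $(2-\varepsilon)^n$, or even $2^{o(n)}$. Theorem~\ref{thm:chi} falls short of both, and a simple example suggests that a different idea is needed. If $G$ is a disjoint union of $k$-cliques, then at least a $2^{-n/k}$ fraction of all vertex sets are $\lceil k/2\rceil$-colorable. An algorithm that tabulates every such set therefore cannot save more than $n/k$ in the exponent.

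A more modest goal is to close the gap between our $n/k^2$ and this $n/k$. Together with the sampling argument of Proposition~\ref{prop:coloring}, that would point to a running time of about $2^{n-\sqrt n}$. Our analysis uses only the worst-case differences~\eqref{eq:mono} of $\Psi$, although its typical differences are smaller. The obstacle to exploiting this is that a subgraph with polynomially large degrees may be highly irregular.

Two restrictions of our algorithms also remain. The sampling argument relies on colors being interchangeable, so Theorem~\ref{thm:chi} does not extend to list coloring with lists of arbitrary length. In addition, all of our algorithms use exponential space.

\end{document}
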